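\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\def\vac{|0\rangle}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\OO{\mathcal{O}}
\def\Vir{\mathrm{Vir}}
\def\ceff{c_{\mathrm{eff}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Non-lisse vertex operator algebras of effective central charge one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simple, strongly finitely generated vertex operator algebras of CFT type that have effective central charge at most one and are not $C_2$-cofinite. They are the simple universal Virasoro algebras, the free boson with any background charge, the singlet algebras $\M(p)$, and their orbifolds $\M(p)^+$. We make no assumption on the central charge, on unitarity, or on the structure of the algebra as a Virasoro module. The same algebras are characterized by the property that their associated scheme has a generically reduced component of dimension one.
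\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vertex operator algebras and their growth}

All vertex algebras below are complex and purely even; see \cite{FHL,K} for the general theory. We write $\vac$ for the vacuum, $T$ for the translation operator, and $Y(a,z)=\sum a_{(n)}z^{-n-1}$. A \emph{vertex operator algebra} will always be of CFT type. Thus it has a conformal vector $L$ of some central charge $c$, with modes $L_n=L_{(n+1)}$, and the eigenspaces of $L_0$ satisfy
\[
V=\bigoplus_{n\in\ZZ_+}V_n\,,\qquad V_0=\CC\vac\,,\qquad \dim V_n<\infty\,,
\]
where $\ZZ_+=\{0,1,2,\dots\}$. A \emph{singular vector} is an eigenvector of $L_0$ killed by all $L_n$ with $n\ge1$. One calls $V$ \emph{strongly finitely generated} if it is spanned by the vectors $a^1_{(-n_1)}\cdots a^l_{(-n_l)}\vac$ with $n_i\ge1$ and the $a^i$ in a fixed finite set.

The size of $V$ is measured by its \emph{effective central charge}
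\begin{equation}\label{ceff}
\ceff(V)=\frac6{\pi^2}\,\limsup_{y\to0^+}\ y\log\sum_{n\ge0}e^{-ny}\dim V_n\,.
\end{equation}
It equals $1$ for a free boson. For a strongly rational algebra it is the number $c-24h_{\min}$ studied in \cite{DM2}, where $h_{\min}$ is the least conformal weight of a module.

\subsection{The associated variety}

The quotient $R_V$ of $V$ by the span of all $a_{(-2)}b$ is a graded Poisson algebra, with product $a_{(-1)}b$ and bracket $a_{(0)}b$ \cite{Z}. It is finitely generated if $V$ is strongly finitely generated. Its spectrum is the \emph{associated scheme} of $V$, and the set $X_V$ of closed points is the \emph{associated variety} \cite{Ar}. We regard a point $x\in X_V$ as a linear function on $V$ such that
\[
x(\vac)=1\,,\qquad x(a_{(-1)}b)=x(a)\,x(b)\,,\qquad x(a_{(-2)}b)=0\,.
\]
The grading makes $X_V$ a cone, whose vertex $0$ is the projection onto $V_0$. The algebra $V$ is \emph{lisse}, or \emph{$C_2$-cofinite}, if $\dim R_V<\infty$. For strongly finitely generated $V$, this means that $X_V=\{0\}$.

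\subsection{Algebras of effective central charge one}

If $\ceff(V)<1$, then $L$ generates a Virasoro minimal model, and $V$ is lisse. So $1$ is the least effective central charge of a non-lisse algebra. The classification of theories at this value goes back to the work of Ginsparg \cite{G} and Kiritsis \cite{Ki} on rational unitary models with $c=1$. For rigorous results on these see \cite{DJ}. Non-unitary rational models are studied in \cite{F}, and lisse logarithmic ones in \cite{ALM1,ALM2}. Our subject is the other half of the classification.

\begin{problem}\label{p1}
Find all simple, strongly finitely generated vertex operator algebras $V$ that are not lisse and have $\ceff(V)\le1$.
\end{problem}

Apart from the Virasoro algebra and the free boson, the basic examples are Kausch's singlet algebras \cite{Ka}. The first members of this series were found by solving the Jacobi identities for the Virasoro field and one primary field of small weight \cite{BF,KW}. Such computations go one weight at a time, and the completeness of the resulting lists is the question raised in \cite{EHH}. For $c=1$, subalgebras of the free boson and of rank one lattice algebras were studied in \cite{DG,CGH}, and conformal nets were classified in \cite{C,X} under a hypothesis on their Virasoro decomposition. Each of these works fixes the generators, fixes an ambient algebra, or assumes unitarity. As far as we know, Problem \ref{p1} itself has remained open.

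One can also ask that $V$ be as small as possible in a geometric sense.

\begin{problem}\label{p2}
Find all simple, strongly finitely generated vertex operator algebras whose associated scheme has a generically reduced irreducible component of dimension one.
\end{problem}

Nothing is assumed here about the other components, or about the growth of $V$. We solve both problems and find that they have the same answer. We do not treat the lisse algebras with $\ceff=1$.

\subsection{Plan of the paper}

Section \ref{s-main} describes the algebras and states the classification. Section \ref{s-prel} contains two counting lemmas and the results that we take from the literature. The main one is the recent construction, by Dong, Gao, Ren and Zhu \cite{DGRZ}, of a simple graded vertex algebra from a point of $X_V$.

In Section \ref{s-filt}, we show that in both problems this graded algebra is a single free boson. In Section \ref{s-free}, we deduce that $V$ embeds in a completion of the free boson and acts on a Fock module whose lowest weight is a formal parameter.

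In Section \ref{s-sing}, we specialize this parameter to zeros of the Kac determinant. This gives equations for the central charge and for the weight of any singular vector of $V$, and we solve them. The list is then obtained in Section \ref{s-proof}. In Section \ref{s-conv}, we check that each algebra on it solves both problems.

\section{Classification results}\label{s-main}

We parametrize the central charge by
\[
c(t)=13-6t-6t^{-1}\,,\qquad t\in\CC^\times\,,
\]
so that $c(t)=c(t^{-1})$.

\subsection{The Virasoro algebra and the free boson}

Let $\Vir^c$ be the universal Virasoro vertex algebra. It is simple unless $c=c(p/q)$ with coprime integers $p,q\ge2$, in which case it has a singular vector of weight $(p-1)(q-1)$ \cite{FF,IK}.

Let $\F=\CC[J_{(-1)},J_{(-2)},\dots]\vac$ be the free boson, generated by a vector $J$ with $[J_{(m)},J_{(n)}]=m\delta_{m,-n}$. For $Q\in\CC$, we denote by $\F(Q)$ this algebra with the conformal vector
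\[
L=\tfrac12\,J_{(-1)}J+Q\,TJ\,,\qquad c=1-12Q^2\,.
\]
The substitution $J\mapsto-J$ identifies $\F(Q)$ with $\F(-Q)$.

\subsection{The singlet algebras}\label{s-singlet}

For an integer $p\ge2$, let $\W(p)$ be the triplet subalgebra of the lattice vertex algebra $V_{\ZZ\sqrt{2p}}$, and let $\W(1)=V_{\ZZ\sqrt2}$. These are simple vertex operator algebras of central charge $c(p)$. The group $PSL_2(\CC)$ acts on $\W(p)$ by automorphisms, and
\begin{equation}\label{trip}
\W(p)=\bigoplus_{j\in\ZZ_+}E_j\otimes\LL_j\,,\qquad \delta_j=j(j+1)p-j\,.
\end{equation}
Here $E_j$ is the irreducible representation of dimension $2j+1$, and $\LL_j$ is the irreducible Virasoro module of lowest weight $\delta_j$; see \cite{AM,ALM1} for $p\ge2$ and \cite{DG} for $p=1$.

The lattice grading defines a maximal torus of $PSL_2(\CC)$. The fixed points of this torus and of its normalizer are the \emph{singlet algebra} and its orbifold:
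\[
\M(p)=\bigoplus_{j\in\ZZ_+}\LL_j\,,\qquad
\M(p)^+=\bigoplus_{j\in2\ZZ_+}\LL_j\,.
\]
Both lie in $\F(Q)$ with $Q=(p-1)/\sqrt{2p}$, and $\M(1)=\F(0)$. We write $W^j$ for a singular vector of $\M(p)$ of weight $\delta_j$. In particular, $W^1$ has weight $2p-1$ and $W^2$ has weight $6p-2$.

\subsection{Solution of Problems \ref{p1} and \ref{p2}}

\begin{theorem}\label{t-main}
For a simple, strongly finitely generated vertex operator algebra $V$, the following conditions are equivalent.
\begin{enumerate}
\item $V$ is not lisse, and $\ceff(V)\le1$.
\item The scheme $\Spec R_V$ has a generically reduced component of dimension one.
\item $V$ is isomorphic to one of the algebras
\begin{align*}
&\Vir^c\,, && c\ne c(p/q)\ \text{ for all coprime } p,q\ge2\,;\\
&\F(Q)\,, && Q\in\CC\,;\\
&\M(p)\,, && p\ge2\,;\\
&\M(p)^+\,, && p\ge1\,.
\end{align*}
\end{enumerate}
\end{theorem}

The central charge and the character distinguish the algebras in (c), except for the isomorphism $\F(Q)\simeq\F(-Q)$. Sections \ref{s-filt}--\ref{s-proof} show that each of (a) and (b) implies (c). The converse implications are proved in Section \ref{s-conv}.

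\section{Preliminary observations}\label{s-prel}

\subsection{The graded algebra at a point}

A decreasing filtration $G^s$ of a vertex algebra will be called \emph{multiplicative} if $G^s$ is the whole algebra for $s\le0$ and
\[
(G^s)_{(n)}\,G^{s'}\subset G^{s+s'-n-1}\,,\qquad n\in\ZZ\,.
\]
Then $TG^s\subset G^{s+1}$, and the associated graded space is a graded vertex algebra.

\begin{theorem}[{\cite[Section 3]{DGRZ}}]\label{t-dgrz}
Let $V$ be a simple, strongly finitely generated vertex operator algebra, and let $x\in X_V$. There is a multiplicative filtration $G^s$ $(s\in\frac12\ZZ)$ of\/ $V$ with the following properties.
\begin{enumerate}
\item $G^{1/2}=\ker x$ and $\bigcap_s G^s=0$.
\item If $x(a)=0$ and $x(a_{(0)}V)=0$, then $a\in G^1$.
\item The associated graded vertex algebra $A=\bigoplus_s A(s)$ is simple, and all $A(s)$ are finite dimensional.
\end{enumerate}
\end{theorem}

As in \cite{DGRZ}, we will restrict $A$ by comparing its growth with that of $V$. The estimates that we need are proved next.

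\subsection{Two counting lemmas}

Given homogeneous vectors $b^1,\dots,b^r$ of a graded vertex algebra, a \emph{word} of length $l$ in them is a vector $b^{i_1}_{(n_1)}\cdots b^{i_l}_{(n_l)}\vac$ with arbitrary $n_j\in\ZZ$. Set $\gamma=\pi\sqrt{2/3}$.

\begin{lemma}\label{l-count}
In Theorem \ref{t-dgrz}, suppose that $\ceff(V)\le1$. Fix finitely many homogeneous vectors of $A$ and a function $l(n)=o(n)$. Then the words of degree at most $n$ and length at most $l(n)$ span a space of dimension at most $\exp\bigl((\gamma+o(1))\sqrt n\bigr)$.
\end{lemma}

\begin{proof}
Lift the given vectors to $V$, and choose $C$ so that the lifts lie in $V_{\le C}$. A word of degree $s$ and length $l$ then lifts to the same word in the lifts, which lies in $G^s\cap V_{\le s+Cl}$. Linearly independent words have linearly independent lifts. Hence the dimension in question is at most $\dim V_{\le N}$, where $N=n+Cl(n)$. By \eqref{ceff},
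\[
\log\dim V_{\le N}\le Ny+(1+o(1))\,\frac{\pi^2}{6y}\qquad(y\to0^+)\,,
\]
and we take $y=\pi/\sqrt{6N}$.
\end{proof}

Let $P(n)$ be the number of partitions of $n$. Then $\log P(n)\sim\gamma\sqrt n$, and almost all partitions of $n$ have at most $n^{2/3}$ parts \cite{EL}. So one free boson already attains the bound of Lemma \ref{l-count}. The next lemma will show that there is no room for a second tensor factor.

\begin{lemma}\label{l-zero}
Let $U=\bigoplus_{s\in\frac12\ZZ_+}U(s)$ be a simple graded vertex algebra with finite dimensional components, such that $U\ne U(0)=\CC\vac$. There are a homogeneous $u\in U$ and a constant $C$ such that, for every $k\ge1$, the words in $u$ of length at most $k$ and degree at most $Ck^2$ span a space of dimension at least $2^k$.
\end{lemma}

\begin{proof}
Let $\epsilon\colon U\to\CC$ be the projection onto $U(0)$, and take a nonzero $u$ of degree $d>0$. The ideal generated by $u$ is spanned by the vectors $v_{(n)}T^ju$, and it contains $\vac$. Since $\epsilon(Y(v,z)T^ju)=(-\partial_z)^j\epsilon(Y(v,z)u)$, there is a homogeneous $v$, of some degree $d'$, with
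\[
\epsilon(Y(v,z)u)=z^{-d-d'}\,.
\]
We put $C=d+2d'$.

Fix distinct numbers $z_1,\dots,z_k$. For $S\subset\{1,\dots,k\}$, let
\[
\xi_S=\prod_{i\in S}Y(u,z_i)\vac\ \in\ \prod_s U(s)\,,
\]
where each component is understood as the value of a rational function. These components are linear combinations of words of length $|S|$. It suffices to show that a nontrivial combination $\xi=\sum c_S\xi_S$ has a nonzero component of degree at most $Ck^2$.

Choose $I$ maximal among the sets with $c_I\ne0$, and consider the rational function
\[
f(w)=\sum_S c_S\ \epsilon\Bigl(\prod_{j\in I}Y(v,w_j)\prod_{i\in S}Y(u,z_i)\vac\Bigr)
\]
of the variables $w_j$, $j\in I$. If we multiply $f$ by $\prod_{j\in I}(w_j-z_j)^{d+d'}$ and set $w_j=z_j$, we get $c_I$. So $f\ne0$. The grading bounds the orders of the poles, so that $Df$ is a polynomial for
\[
D=\prod_{j<j'}(w_j-w_{j'})^{2d'}\ \prod_{j\in I}\ \prod_{i=1}^k(w_j-z_i)^{d+d'}\,,\qquad \deg D\le Ck^2\,.
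\]
In the expansion of $f(\lambda w)$ at $\lambda=\infty$, the component of $\xi$ of degree $s$ contributes a multiple of $\lambda^{-s-|I|d'}$. If all components with $s\le Ck^2$ were zero, then $(Df)(\lambda w)$ would tend to $0$ for generic $w$. This is impossible for a nonzero polynomial.
\end{proof}

\subsection{Verma modules}\label{s-verma}

The facts recalled here can be found in \cite{FF,IK}. Let $M(c,h)$ be the Virasoro Verma module with lowest weight vector $v$, and let $\dagger$ be the anti-involution $L_n\mapsto L_{-n}$. The Shapovalov form of $M(c(t),h)$ is degenerate at level $n$ if and only if $h$ is one of the numbers
\[
h_{r,s}(t)=\frac{(rt-s)^2-(t-1)^2}{4t}\,,\qquad r,s\ge1\,,\quad rs\le n\,.
\]
At each level a Verma module has at most one singular vector, up to a scalar. For $h=h_{r,1}(t)$, the one at level $r$ is $\chi_r(t)v$, where \cite{BS}
\begin{equation}\label{bsa}
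\chi_r(t)=\sum_{\substack{n_1+\dots+n_k=r\\ n_i\ge1}}\ \prod_{s}\bigl(-t\,s(r-s)\bigr)\ L_{-n_1}\cdots L_{-n_k}\,.
\end{equation}
The product runs over those $s\in\{1,\dots,r-1\}$ that are not of the form $n_1+\dots+n_i$.

We also need the Feigin--Fuchs formula for the action of $\chi_r(t)$ on a module of tensor densities, in the following special case. Let $W_n$ be operators lowering the degree by $n$ on a $\ZZ_+$-graded Virasoro module, with $[L_m,W_n]=((\delta-1)m-n)W_{m+n}$. Then for $v$ of degree zero,
\begin{equation}\label{ff}
\begin{gathered}
\chi_r(t)^\dagger\,W_{-r}\,v=W_r\,\chi_r(t)\,v=\Phi_r(\delta,t)\,W_0v\,,\\
\Phi_r(\delta,t)=\prod_{j=0}^{r-1}\bigl(\delta-j(j+1)t+j\bigr)\,.
\end{gathered}
\end{equation}
For example, $\chi_2=L_{-1}^2-tL_{-2}$ gives $\delta(\delta+1)-2t\delta$. The roots of $\Phi_r$ are the weights $h_{2j+1,1}(t)$ allowed by the fusion rule of $h_{r,1}(t)$ with itself.

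Let us call $r$ \emph{regular} for $t$ if the Shapovalov form of $M(c(t),h_{r,1}(t))$ has a one-dimensional kernel at level $r$.

\begin{lemma}\label{l-reg}
If $t\notin\QQ$, or $t\in\QQ_{>0}$, or $t\in\QQ_{\le-1}$, then infinitely many $r$ are regular for $t$.
\end{lemma}

\begin{proof}
If the form is nondegenerate below level $r$, then its kernel at level $r$ consists of singular vectors, and $r$ is regular. So we must exclude solutions of $h_{r',s'}=h_{r,1}$ with $r's'<r$. Such a solution has $r'<r$ and satisfies
\[
(r'-r)t=s'-1\qquad\text{or}\qquad(r'+r)t=s'+1\,.
\]
Neither equation can hold for $t\notin\QQ$. For $t\le-1$ only the first can hold, and it gives $r's'\ge r'(1+r-r')\ge r$. For $t=p/q>0$ in lowest terms only the second can hold. If $q$ divides $r$, it implies $q\mid r'$ and then $s'\ge r/q$. So again $r's'\ge r$.
\end{proof}

\subsection{Subalgebras of the singlet algebra}

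The following is a standard argument of quantum Galois theory (cf.\ \cite{DM1,DG}).

\begin{lemma}\label{l-sub}
If $|i-j|\le l\le i+j$ and $i+j+l$ is even, then $Y(W^i,z)W^j$ has a nonzero component in $\LL_l$. The only vertex subalgebras of $\M(p)$ containing $L$ are $\Vir^{c(p)}$, $\M(p)^+$ and $\M(p)$.
\end{lemma}

\begin{proof}
In \eqref{trip}, write $W^j=e_j\otimes v_j$, where $e_j\in E_j$ has weight zero. The map
\[
E_i\otimes E_j\to\W(p)((z))\,,\qquad e\otimes e'\mapsto Y(e\otimes v_i,z)(e'\otimes v_j)
\]
is equivariant. It is injective because $\W(p)$ is simple \cite[Lemma 3.1]{DM1}. For the stated values of $l$, the vector $e_i\otimes e_j$ has a nonzero component in $E_l$, since the Legendre polynomial of degree $l$ occurs in the product of those of degrees $i$ and $j$. This proves the first claim.

A subalgebra containing $L$ is a Virasoro submodule, hence a sum of some of the $\LL_j$. If it contains $\LL_j$ for some $j>0$, then it contains $\LL_2$, and therefore all $\LL_l$ with $l$ even. If this $j$ is odd, then products with $W^2$ give all odd $l$ as well.
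\end{proof}

\section{Reduction to a single free boson}\label{s-filt}

By a \emph{Heisenberg filtration} of a vertex operator algebra $V$ we mean a multiplicative filtration $G^s$ $(s\in\ZZ)$ with the following properties: $\bigcap G^s=0$, the vector
\[
\ell=L-\tfrac12\vac
\]
lies in $G^1$, and there is an isomorphism $\F\simeq\gr V$ taking $J$ to the class $\theta\in G^1/G^2$ of $\ell$.

\begin{proposition}\label{p-filt}
Every solution of Problem \ref{p1} or Problem \ref{p2} has a Heisenberg filtration.
\end{proposition}

\subsection{The class of the conformal vector}\label{s-theta}

Take $x\in X_V\setminus\{0\}$, and apply Theorem \ref{t-dgrz}. Since $L_{(0)}=T$ and $x(TV)=0$, the vector $L-x(L)\vac$ lies in $G^1$. Its class $\theta\in A(1)$ satisfies
\begin{equation}\label{theta}
\theta_{(0)}=0\,,\qquad \theta_{(1)}\theta=2x(L)\vac\,,
\end{equation}
the first equation because $T$ raises the filtration.

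Suppose that $A(1/2)=0$. As $x\ne0$, there is $a\in V_n$ with $n>0$ and $x(a)\ne0$. Then $a-x(a)\vac\in G^1$, and its class $\theta'\in A(1)$ satisfies
\begin{equation}\label{theta2}
\theta_{(1)}\theta'=n\,x(a)\vac\ne0\,.
\end{equation}

\subsection{Proof of Proposition \ref{p-filt} for Problem \ref{p1}}

Since $V$ is not lisse, a point $x\ne0$ exists. We first note that $A$ contains neither two independent free bosons in degree $1$ nor a $\beta\gamma$-system in degree $1/2$. Indeed, in either case the pairs of partitions of $n$ with at most $n^{2/3}$ parts give $\exp((2\gamma+o(1))\sqrt n)$ independent words of degree at most $2n$. This contradicts Lemma \ref{l-count}.

If $a\in G^{1/2}\setminus G^1$, then by Theorem \ref{t-dgrz}(b) we have $x(a_{(0)}b)\ne0$ for some $b\in\ker x$. The classes of $a$ and $b$ in $A(1/2)$ then generate a $\beta\gamma$-system. Hence $A(1/2)=0$. If $x(L)=0$, then by \eqref{theta} and \eqref{theta2} the vectors $\theta,\theta'$ generate two independent free bosons. Hence $x(L)\ne0$, and by moving $x$ along its ray we may assume that $x(L)=1/2$.

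Now $\theta$ generates a copy of $\F$, and $\theta_{(0)}=0$. Therefore $A=\F\otimes U$, where $U$ is the commutant of $\theta$, and $U$ is simple. Suppose that $U\ne\CC\vac$. Multiply the words of Lemma \ref{l-zero}, for $k=\lfloor\varepsilon\sqrt n\rfloor$, by the monomials in $\F$ of degree $n$ with at most $n^{2/3}$ factors. Lemma \ref{l-count} then gives, as $n\to\infty$,
\[
\gamma+\varepsilon\log2\le\gamma\sqrt{1+C\varepsilon^2}\,.
\]
This is false for small $\varepsilon>0$. Thus $A=\F$. \qed

\subsection{Proof of Proposition \ref{p-filt} for Problem \ref{p2}}

Choose $x\ne0$ whose maximal ideal $\mathfrak m\subset R_V$ has $\dim\mathfrak m/\mathfrak m^2=1$. The expression $x(a_{(0)}b)$ defines an alternating form on $\mathfrak m/\mathfrak m^2$, so it vanishes. By Theorem \ref{t-dgrz}(b), we get $\ker x=G^1$ and $A(1/2)=0$.

For $s\in\ZZ$, let $K^s\subset G^s$ be the span of the vectors
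\[
a^1_{(n_1)}\cdots a^l_{(n_l)}\vac\,,\qquad a^i\in\ker x\,,\quad -n_1-\dots-n_l\ge s\,.
\]
This filtration is multiplicative, by induction on $l$ and the formula for the modes of $a_{(n)}b$. Its associated graded algebra is generated by $\ker x/K^2$, which is a quotient of $\mathfrak m/\mathfrak m^2$. A graded vertex algebra generated by one vector of degree $1$, and equal to $\CC$ in degrees at most $0$, has dimension at most $P(n)$ in degree $n$. Hence
\begin{equation}\label{dimb}
\dim V/G^{n+1}\le\dim V/K^{n+1}\le P(0)+\dots+P(n)\,.
\end{equation}
In particular $\dim A(1)\le1$, so \eqref{theta} and \eqref{theta2} show that $x(L)\ne0$. We rescale $x$ so that $x(L)=1/2$. Then $\theta$ generates a copy of $\F$, and by \eqref{dimb} this is all of $A$. \qed

\section{A formal free-field realization}\label{s-free}

In Sections \ref{s-free}--\ref{s-proof}, we fix a simple, strongly finitely generated vertex operator algebra $V$ with a Heisenberg filtration. We denote by $x$ the projection $V\to V/G^1=\CC$, and we choose $Q$ with $c=1-12Q^2$. When $c=c(p)$ for a positive integer $p$, we take $Q$ as in Section \ref{s-singlet}.

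\subsection{Embedding in a completed Fock space}\label{s-emb}

The ordered monomials
\begin{equation}\label{mono}
\ell_{(-n_1)}\cdots\ell_{(-n_l)}\vac\,,\qquad n_1\ge\dots\ge n_l\ge1\,,
\end{equation}
span the subalgebra generated by $L$, and their classes form a basis of $\gr V$. It follows that this subalgebra is $\Vir^c$, that $\Vir^c\cap G^s$ is spanned by the monomials \eqref{mono} with $\sum n_i\ge s$, and that
\begin{equation}\label{dense}
V=\Vir^c+G^s\qquad\text{for every } s\,.
\end{equation}

The algebra $\F(Q)$ also has a Heisenberg filtration. Let $G^s\F$ be the image of $\bigoplus_{n\ge s}\F_n$ under the vertex algebra automorphism $J\mapsto J'=J-\vac$. Since
\[
\ell=J'+\tfrac12J'_{(-1)}J'+Q\,TJ'\,,
\]
the required properties hold. Therefore both $V/G^s$ and $\F/G^s\F$ are identified with the same quotient of $\Vir^c$. Passing to the limit, we obtain an injection
\[
\iota\colon V\to\widehat\F:=\varprojlim\F/G^s\F\,.
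\]
It is the identity on $\Vir^c$, and by continuity it preserves all products $a_{(n)}b$. We write $x$ also for the projection $\widehat\F\to\F/G^1\F=\CC$.

\begin{lemma}\label{l-uniq}
Every singular vector $W\in\widehat\F$ has $x(W)\ne0$. In particular, $\widehat\F$ and $V$ have at most one singular vector of each weight, up to a scalar.
\end{lemma}

\begin{proof}
Let $\bar W\ne0$ be the leading term of $W$, of degree $s$, in the associated graded space. For $n\ge1$, the vector $\theta_{(n)}\bar W$ is the class of $L_{n-1}W$ in degree $s-n$. This class is zero, because $L_{n-1}W$ is a multiple of $W$. A vector of the Fock space killed by all $\theta_{(n)}$ with $n\ge1$ is a multiple of the vacuum. So $s=0$.
\end{proof}

\subsection{Action on a generic Fock module}

We next turn $x$ into a module with a large formal lowest weight. A lifting of points of $X_V$ to functions on the Zhu algebra, in a different situation, is also the strategy of \cite{DGRZ}.

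For $a\in V_\Delta$, write $a_n=a_{(n+\Delta-1)}$, and extend this notation linearly. A $\ZZ_+$-graded $V$-module is given by operators $a_n$ lowering the degree by $n$, with $\vac_n=\delta_{n,0}$, that satisfy the Borcherds identity. Let $\hbar$ be an invertible scalar, and put $\rho_n(a)=\hbar^\Delta a_n$ for $a\in V_\Delta$. The Borcherds identity then says that, for all $a,b\in V$ and $k,m,n\in\ZZ$,
\begin{equation}\label{bor}
\begin{split}
&\sum_{j\ge0}\hbar^{m+j+1}\rho_n\Bigl(\bigl(\tbinom{k+L_0-1}{j}a\bigr)_{(m+j)}b\Bigr)\\
&\quad=\sum_{j\ge0}(-1)^j\tbinom mj\Bigl(\rho_{k+m-j}(a)\rho_{n-k-m+j}(b)-(-1)^m\rho_{n-k-j}(b)\rho_{k+j}(a)\Bigr).
\end{split}
\end{equation}

Let $\hbar$ now be a formal variable. Let $\Pi=\F\otimes\CC((\hbar))$ be the Fock module on which $J_0=\hbar^{-1}$, and let $v$ be its generator. Then $L_0v=hv$, where
\[
h=\tfrac12\hbar^{-2}-Q\hbar^{-1}
\]
is transcendental over $\CC$.

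\begin{proposition}\label{p-mod}
The action of\/ $\Vir^c$ on $\Pi$ extends to a structure of $\ZZ_+$-graded $V$-module, linear over $\CC((\hbar))$, such that
\[
a_0v=\hbar^{-\Delta}\bigl(x(a)+O(\hbar)\bigr)v\,,\qquad a\in V_\Delta\,.
\]
\end{proposition}

\begin{proof}
First let $a\in\F$, viewed as a polynomial in the $J_{(-k-1)}$ with $k\ge0$. The series $\sum_n\rho_n(a)z^{-n}$ is obtained by substituting
\[
J_{(-k-1)}\mapsto(\hbar z)^{k+1}\,\partial_z^kY(J,z)/k!
\]
and normal ordering. Since $J_0=\hbar^{-1}$, this substitution takes $J_{(-1)}-1$ to a multiple of $\hbar$, and $J_{(-k-1)}$ to a multiple of $\hbar^k$. Hence all $\rho_n(a)$ preserve $\F\otimes\CC[[\hbar]]$, and they are divisible by $\hbar^{\lceil s/2\rceil}$ when $a\in G^s\F$. So the maps $\rho_n$ extend by continuity to $\widehat\F$, and we restrict them to $V$ through $\iota$.

Identity \eqref{bor} holds for $a,b\in\Vir^c$. Apply both sides to a fixed vector of $\F$, and work modulo a fixed power of $\hbar$. Then only finitely many $j$ contribute on each side, with a bound that does not depend on $a$ and $b$. Each of the remaining terms is continuous in $a$ and $b$, since the products and the operator $L_0=\ell_{(1)}$ are continuous. By \eqref{dense}, the identity holds for all $a,b\in V$. The last assertion follows from $a-x(a)\vac\in G^1$.
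\end{proof}

Define $o\colon V\to\CC((\hbar))$ by $a_0v=o(a)v$, and let $\OO=o(V)$. This is the image of the Zhu algebra of $V$ \cite{Z}, which is generated by the images of any set of homogeneous strong generators. Thus $\OO$ is a finitely generated domain containing $\CC[h]$. Applying \eqref{bor} to $v$, with $m=-1$, $n=0$ and $k\ge1$, we get $\sum_{i=0}^{k-1}a_ib_{-i}v\in\OO v$. Therefore
\begin{equation}\label{inO}
a_ib_{-i}v\in\OO v\,,\qquad a,b\in V\,,\quad i\ge0\,.
\end{equation}
Chevalley's theorem, applied to the dominant map $\Spec\OO[w^{-1}]\to\Spec\CC[h]$, gives the following.

\begin{lemma}\label{l-chev}
Let $0\ne w\in\OO$. For all but finitely many $h_0\in\CC$, there is a $\CC$-algebra homomorphism $\phi\colon\OO\to\CC$ with $\phi(h)=h_0$ and $\phi(w)\ne0$.
\end{lemma}

\section{Singular vectors}\label{s-sing}

\subsection{Equations at the zeros of the Kac determinant}

The next lemma is an algebraic form of the factorization of the residues of conformal blocks \cite{Za}. For $a\in V$ and $c=c(t)$, define $\alpha_r^\pm(a)$ by
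\[
\chi_r(t)^\dagger\,a_{-r}\,v=\alpha_r^+(a)\,v\,,\qquad
a_r\,\chi_r(t)\,v=\alpha_r^-(a)\,v\,.
\]

\begin{lemma}\label{l-kac}
We have $\alpha_r^\pm(a)\in\OO$. If $r$ is regular for $t$, and $\phi\colon\OO\to\CC$ is a homomorphism with $\phi(h)=h_{r,1}(t)$, then
\[
\phi(\alpha_r^+(a))\;\phi(\alpha_r^-(a))=0\,.
\]
\end{lemma}

\begin{proof}
For a partition $\lambda$ of $r$, let $L_{-\lambda}$ be the corresponding ordered monomial. Define $\Gamma_{\lambda\mu}$, $f_\lambda$, $g_\mu$ and $\nu$ as the eigenvalues on $v$ of
\[
L_{-\lambda}^\dagger L_{-\mu}\,,\qquad L_{-\lambda}^\dagger a_{-r}\,,\qquad a_rL_{-\mu}\,,\qquad a_ra_{-r}\,,
\]
respectively. They all lie in $\OO$, by the commutator formula and \eqref{inO}. Together they form the matrix of $P(r)+1$ linear functions evaluated on $P(r)+1$ vectors of the degree $r$ component of $\Pi$. Since this component has dimension $P(r)$, the determinant of the matrix vanishes:
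\[
\nu\det\Gamma=g^{\mathsf T}\operatorname{adj}(\Gamma)\,f\,.
\]
Now apply $\phi$. The symmetric matrix $\phi(\Gamma)$ represents the Shapovalov form, and its kernel is spanned by the coefficient vector $\chi$ of $\chi_r(t)$. So its adjugate is a nonzero multiple of $\chi\chi^{\mathsf T}$. It remains to note that $\chi^{\mathsf T}f=\alpha_r^+(a)$ and $g^{\mathsf T}\chi=\alpha_r^-(a)$.
\end{proof}

\subsection{Solving the equations}

From now on we write $c=c(t)$ with $|t|\ge1$.

\begin{proposition}\label{p-sing}
If\/ $V$ has a singular vector of weight $\delta>0$, then $t=p/q$ for coprime positive integers $p,q$, and
\[
\delta=(mp-1)(mq-1)\qquad\text{for some integer } m\ge1\,.
\]
\end{proposition}

\begin{proof}
Let $W$ be the singular vector. By Lemma \ref{l-uniq} and Proposition \ref{p-mod}, we have $o(W)\ne0$. By \eqref{ff}, $\alpha_r^\pm(W)=\Phi_r(\delta,t)\,o(W)$. Since $h_{r,1}(t)$ is a quadratic polynomial in $r$, Lemmas \ref{l-reg} and \ref{l-chev} provide a regular $r$ and a homomorphism $\phi$ with $\phi(h)=h_{r,1}(t)$ and $\phi(o(W))\ne0$. Lemma \ref{l-kac} gives $\Phi_r(\delta,t)=0$. Hence
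\begin{equation}\label{d1}
\delta=j(j+1)t-j\qquad\text{for some } j\ge1\,.
\end{equation}
In particular, $t$ is a positive rational number $p/q$.

Lemma \ref{l-reg} now applies to $t^{-1}$ as well. The same argument gives
\[
\delta=j'(j'+1)t^{-1}-j'\qquad\text{for some } j'\ge1\,.
\]
Comparing the two expressions, we find
\[
(jt+j')\bigl((j+1)t-j'-1\bigr)=0\,.
\]
So $t=(j'+1)/(j+1)$ and $j+1=mq$ for some $m\ge1$. Substituting this into \eqref{d1} yields the formula for $\delta$.
\end{proof}

\section{Proof of the classification}\label{s-proof}

We now show that $V$ is on the list in Theorem \ref{t-main}(c). By Proposition \ref{p-filt}, this proves that each of (a) and (b) implies (c).

\subsection{The case $V_1\ne0$}

Take a nonzero $a\in V_1$. Since $x(L_0a)=x(a)$, the class of $a-x(a)\vac$ in $G^1/G^2$ is $x(a)\theta$.

Suppose that $x(a)=0$, so that $a\in G^2$. The class $\bar a\in G^2/G^3$ is killed by $\theta_{(1)}$, because $L_0a=a\in G^2$. Hence $\bar a=\beta\,T\theta$ for some $\beta\in\CC$. From $a_{(3)}a=0$ and $(T\theta)_{(3)}T\theta=-6\vac$, we get $\beta=0$. Then $a\in G^3$, and $L_1a=\ell_{(2)}a$ lies in $G^1\cap V_0=0$. So $a$ is a singular vector, contradicting Lemma \ref{l-uniq}.

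We may therefore assume that $x(a)=1$. Then $a_{(1)}a=\vac$, and $a$ generates a copy of $\F$. As a module over the modes $a_{(n)}$ with $n\ne0$, we have $V=\F\otimes\Omega$, where $\Omega$ is the common kernel of the $a_{(n)}$ with $n\ge1$. The leading term of a nonzero vector of $\Omega$ is killed by all $\theta_{(n)}$ with $n\ge1$, so it has degree zero. Thus $x$ is injective on $\Omega$, and $V=\F$. The condition $L_0a=a$ forces $L=\frac12a_{(-1)}a+Q'\,Ta$ for some $Q'$, so $V\simeq\F(Q')$.

\subsection{The case $V_1=0$, $t\notin\QQ_{>0}$}

When $V_1=0$, the simple algebra $V$ has a nondegenerate symmetric invariant bilinear form with $(\vac,\vac)=1$ \cite{Li}. Different weight spaces are orthogonal, and $L_n$ is adjoint to $L_{-n}$. We will use this form in all remaining cases.

The space $(\Vir^c)^\perp$ is a Virasoro submodule. If it is nonzero, its vectors of least weight are singular vectors of positive weight. For $t\notin\QQ_{>0}$, Proposition \ref{p-sing} rules this out. Hence $V=\Vir^c$.

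\subsection{The case $V_1=0$, $t=p$ a positive integer}

By Proposition \ref{p-sing}, every singular vector $W\in V$ has weight $\delta_j$ for some $j$. By Lemma \ref{l-uniq}, $\iota(W)$ is then a multiple of $W^j\in\M(p)\subset\widehat\F$. In particular, $W$ generates an irreducible Virasoro module.

We claim that $V$ is the sum of these modules. Let $N$ be a sum of finitely many of them on which the form is nondegenerate, and suppose that $N^\perp\ne0$. The lowest weight space of $N^\perp$ consists of singular vectors, so it is a line $\CC W$. The form is nondegenerate on $N^\perp$, so $(W,W)\ne0$. Hence the form is nondegenerate on the irreducible module generated by $W$, and we can add this module to $N$. Each such step raises the lowest weight of $N^\perp$, which proves the claim.

Thus $\iota$ identifies $V$ with a vertex subalgebra of $\M(p)$ containing $L$. By Lemma \ref{l-sub}, this is $\Vir^{c(p)}$, $\M(p)^+$ or $\M(p)$.

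\subsection{The case $V_1=0$, $t=p/q$ with $p>q\ge2$}

We show that this case does not occur. Let $W\in\Vir^c\subset V$ be the singular vector of weight $\delta=(p-1)(q-1)$. By Proposition \ref{p-sing}, the submodule $(\Vir^c)^\perp$ vanishes in weights less than $\delta$. Hence
\begin{equation}\label{low}
V_n=\Vir^c_n\qquad\text{for } n<\delta\,.
\end{equation}

The vector $W$ is orthogonal to $\Vir^c$, so it has a partner in $V$ outside $\Vir^c$. We describe such a partner by varying the central charge, as is done for logarithmic partners in \cite{VJS}. Identify the spaces $\Vir^{c(\tau)}$, for all $\tau$, by means of their monomial bases. The operators $L_{-m}$ with $m\ge1$ do not depend on $\tau$, while the operators $L_m^\tau$ and the invariant form $(\ ,\ )_\tau$ do. Put
\[
y_m=\frac{d}{d\tau}\Big|_{\tau=t}L^\tau_mW\ \in\ \Vir^c_{\delta-m}\,,\qquad m\ge1\,.
\]
Since the form on $V_\delta$ is nondegenerate, there is $\psi\in V_\delta$ with
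\[
(u,\psi)=\frac{d}{d\tau}\Big|_{\tau=t}(u,W)_\tau\,,\qquad u\in\Vir^c_\delta\,.
\]
Taking $u=L_{-m}u'$ and using $L_mW=0$, we get $(u',L_m\psi)=(u',y_m)$ for all $u'\in\Vir^c_{\delta-m}$. By \eqref{low}, this means that
\begin{equation}\label{psi}
L_m\psi=y_m\,,\qquad m\ge1\,.
\end{equation}

For a vector $a$ of weight $\delta$ in any vertex operator algebra, the commutator formula reads
\[
[L_m,a_n]=\bigl((\delta-1)m-n\bigr)a_{m+n}+\sum_{i\ge1}\binom{m+1}{i+1}(L_ia)_{m+n}\,.
\]
Iterating it, we obtain the following extension of \eqref{ff}. On a vector of degree zero in a $\ZZ_+$-graded module, $\chi_r(\tau)^\dagger a_{-r}$ and $a_r\chi_r(\tau)$ act as the operators
\begin{equation}\label{ward}
\Phi_r(\delta,\tau)\,a_0+\sum_{i\ge1}\bigl(B_i^\pm(\tau)L_ia\bigr)_0\,,
\end{equation}
with the signs $+$ and $-$, respectively. Here the $B_i^\pm(\tau)$ are polynomials in $\tau,L_1,L_2,\dots$ that depend only on $r$ and $\delta$.

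For $u\in\Vir^c$, let $Z_u$ be the polynomial that expresses the eigenvalue of $u_0$ on a lowest weight vector in terms of its weight. Then $o(u)=Z_u(h)$. In particular $Z_W\ne0$, by Lemma \ref{l-uniq} and Proposition \ref{p-mod}.

Let $r\ge q$ and $h_0=h_{r,1}(t)$. The numbers $j(j+1)t-j$ increase strictly with $j$, and they equal $\delta$ for $j=q-1\ge1$. Therefore
\begin{equation}\label{simplezero}
\Phi_r(\delta,t)=0\,,\qquad \partial_t\Phi_r(\delta,t)\ne0\,.
\end{equation}

Apply \eqref{ward} to $a=W\in\Vir^{c(\tau)}$, acting on the Verma module $M(c(\tau),h_{r,1}(\tau))$. Both operators kill its lowest weight vector, because $\chi_r(\tau)$ takes this vector into the radical of the Shapovalov form, which is a proper submodule. Differentiating at $\tau=t$, we get
\[
\partial_t\Phi_r(\delta,t)\,Z_W(h_0)+\sum_{i\ge1}Z_{B_i^\pm(t)y_i}(h_0)=0\,.
\]

Next apply \eqref{ward} to $a=\psi$ acting on $\Pi$, with $\tau=t$. By \eqref{psi} and \eqref{simplezero}, every homomorphism $\phi\colon\OO\to\CC$ with $\phi(h)=h_0$ satisfies
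\[
\phi(\alpha_r^\pm(\psi))=\sum_{i\ge1}Z_{B_i^\pm(t)y_i}(h_0)=-\partial_t\Phi_r(\delta,t)\,Z_W(h_0)\,.
\]
For a sufficiently large regular $r$, such a $\phi$ exists and $Z_W(h_0)\ne0$. This contradicts Lemma \ref{l-kac}, and the classification is complete. \qed

\begin{remark}
In Sections \ref{s-free}--\ref{s-proof}, strong finite generation was used only to know that $\OO$ is finitely generated. A vertex subalgebra of $\F(Q)$ containing $L$ inherits a Heisenberg filtration, and for it $\CC[h]\subset\OO\subset\CC[\hbar^{-1}]$, so $\OO$ is finitely generated. Hence every simple subalgebra of $\F(Q)$ containing $L$ is on the list, with no finiteness assumption.
\end{remark}

\section{Growth and associated schemes of the algebras on the list}\label{s-conv}

\subsection{Proof that {\rm(c)} implies {\rm(a)}}

Each algebra $V$ on the list lies between $\Vir^c$ and $\F(Q)$ for some $Q$, so $\ceff(V)=1$. The image of $L$ in $R_\F=\CC[J]$ is $J^2/2$, which is not nilpotent. So $V$ is not lisse.

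The algebras $\M(p)$ and $\M(p)^+$ are simple, being the fixed points of compact groups in a simple vertex operator algebra \cite{DLM}. They are strongly generated by $L$ and $W^i$, with $i=1$ and $i=2$ respectively (cf.\ \cite{Ad,ALM2,DG}). To see this, let $j>0$ be a multiple of $i$. The first nonzero coefficient of the component of $Y(W^i,z)W^j$ in $\LL_{i+j}$, which exists by Lemma \ref{l-sub}, is a singular vector. Since $\delta_{i+j}-\delta_i-\delta_j=2ijp$, it follows that $W^{i+j}$ is a multiple of $W^i_{(-2ijp-1)}W^j$ modulo Virasoro descendants of the lower singular vectors. Strong generation follows by induction on the weight.

\subsection{Proof that {\rm(c)} implies {\rm(b)}}

For $\Vir^c$ and $\F(Q)$, the associated scheme is the affine line. Let $V$ be $\M(p)$ or $\M(p)^+$, strongly generated by $L$ and $W=W^i$ of weight $\delta=\delta_i$. Let $x$ be the restriction to $V$ of the point $J=1$ of $X_\F$. Then $x(L)=1/2$, and $x(W)\ne0$ by Lemma \ref{l-uniq}. The ray through $x$ lies in $X_V$, so it suffices to show that the tangent space at $x$ is one-dimensional. Let $\xi$ be a tangent vector, viewed as a linear function on $V$, with $\xi(L)=0$. We must prove that $\xi(W)=0$.

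Consider the function $\eta=\xi-\kappa x$, where $\kappa=2\xi(W)/x(W)$. It kills all $a_{(-2)}b$ and also $W_{(-1)}W$. Hence
\[
f(z):=\eta(Y(W,z)W)\in z^{-1}\CC[z^{-1}]\,.
\]
Moreover, $\eta(L_{-n}a)=\frac12\delta_{n,2}\,\eta(a)$ for $n\ge1$. Therefore
\[
\eta(Y(W,z)L_{-n}b)=\Bigl(\tfrac12\delta_{n,2}-z^{1-n}\partial_z+(n-1)\delta z^{-n}\Bigr)\eta(Y(W,z)b)\,.
\]
Since $\LL_i$ is irreducible, $\chi_{2i+1}(p)W=0$. This gives a differential equation
\[
\bigl(-2^{-i}\beta\,\partial_z+\mathcal D\bigr)f=0\,,
\]
where $\mathcal D$ lowers the degree in $z$ by at least $3$, and $\beta$ is the sum of the coefficients in \eqref{bsa} of all permutations of $L_{-1}L_{-2}^i$. We have $\beta=-4p$ for $i=1$, and $\beta=64p^2$ for $i=2$. So the term of highest degree in a nonzero Laurent polynomial solution is constant. It follows that $f=0$.

The coefficient of $z^{-2\delta}$ in $Y(W,z)W$ is a nonzero multiple of $\vac$, because the invariant form is nondegenerate on $\LL_i$. Hence $0=\eta(\vac)=-\kappa$, and $\xi(W)=0$. This finishes the proof of Theorem \ref{t-main}. \qed

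\end{document}
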